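\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Defres}{Defres}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
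\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}

\title{Source algebras of blocks whose defect groups are Suzuki $2$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the source algebras of all blocks whose defect groups are Suzuki $2$-groups, refining Eaton's classification up to basic Morita equivalence. In particular Puig's finiteness conjecture holds for Suzuki $2$-groups. The main step applies to arbitrary defect groups: the source of the simple module in a nilpotent $2$-block has finite order in the Dade group. Hence Puig's conjecture also holds for all nilpotent $2$-blocks.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, and let $\cO$ be a complete discrete valuation ring of characteristic zero with residue field $k$. Puig's conjecture asserts that, for a finite $p$-group $P$, only finitely many interior $P$-algebras occur as source algebras of blocks with defect group $P$. It strengthens Donovan's conjecture, which asks only for finitely many Morita equivalence classes. There has been much recent progress on Morita equivalence, including classifications for further nonabelian $2$-groups~\cite{eekls,gautam} and an announced proof of Donovan's conjecture~\cite{openai}. Far less is known about source algebras. As far as we know, Puig's conjecture has been proved only for cyclic groups and for the Klein four group~\cite{cekl}; see the introduction of~\cite{klty}. From now on $p=2$.

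A Suzuki $2$-group is a nonabelian $2$-group which has at least two involutions, and whose involutions form a single orbit under some automorphism~\cite{higman}. Eaton~\cite{eaton} showed that a block with such a defect group is basic Morita equivalent to a block from a short list. A basic Morita equivalence has an endopermutation source, and~\cite{eaton} places no restriction on it. Since the Dade group $D(P)$ of a Suzuki $2$-group is infinite, this leaves infinitely many candidates for the source algebra. We determine exactly which of them occur.

Write $D_t(P)$ for the torsion subgroup of $D(P)$, a finite group. Let $A$ be a source algebra with defect group $P$, and let $v\in D(P)$ be the class of a module $V$. We write $v*A$ for the primitive interior $P$-algebra with defect group $P$ embedded in $\End_k(V)\otimes A$ (see Section~\ref{background}). Our main result is the following.

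\begin{theorem}\label{main}
Let $P$ be a Suzuki $2$-group. Let $\cS$ be the set of isomorphism classes of interior $P$-algebras which are source algebras of the following blocks, with defect group identified with $P$ in any way:
\begin{enumerate}[(i)]
\item blocks of $H=P\rtimes\hat E$, where $\hat E$ is a central extension of an odd order subgroup $E\le\Aut(P)$ by an odd order subgroup of $[\hat E,\hat E]$;
\item principal blocks of groups $H$ with ${}^2B_2(2^{2n+1})\le H\le\Aut({}^2B_2(2^{2n+1}))$, $n\ge1$;
\item blocks of maximal defect of groups $H$ such that $Z(H)\le[H,H]$ and $H/Z(H)$ is a subgroup of $\Aut(PSU_3(2^n))$ containing $PSU_3(2^n)$ with odd index, $n\ge2$.
\end{enumerate}
For $A\in\cS$ let $E_A\le\Out(P)$ be the inertial quotient. Then $(A,v)\mapsto v*A$ is a bijection from
\[\{(A,v): A\in\cS,\ v\in D_t(P)^{E_A}\}\]
onto the set of isomorphism classes of source algebras of blocks of finite groups with defect group $P$.
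\end{theorem}

The blocks in (i)--(iii) are those of~\cite[Theorem 1.1]{eaton}, and we call them \emph{standard}. Two blocks have isomorphic source algebras over $\cO$ if and only if they do over $k$~\cite[7.8]{puig88}. We therefore work over $k$, and the classification holds over $\cO$ as well. As $\cS$ is finite, we obtain:

\begin{corollary}\label{puig}
Puig's conjecture holds for every Suzuki $2$-group.
\end{corollary}

The obstacle is present already for nilpotent blocks. By~\cite{puig88} such a block has source algebra $\End_k(V)\otimes kP$, where the endopermutation module $V$ is a source of its simple module. It is a long-standing conjecture that the class of $V$ is torsion. This is known for $p$-solvable groups by work of Puig (see~\cite{mazza}), and for Klein four defect groups by~\cite{cekl}. Salminen~\cite{sal08,sal09} studied the nilpotent blocks arising from actions on blocks of defect zero, and settled that case for $p\ge5$. We prove the conjecture for $p=2$.

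\begin{theorem}\label{nilpotent}
Let $P$ be any finite $2$-group. The source of the simple module of a nilpotent block with defect group $P$ has finite order in $D(P)$. The source algebras of such blocks are precisely the algebras $v*kP$ with $v\in D_t(P)$.
\end{theorem}

Thus Puig's conjecture holds for nilpotent $2$-blocks, and so for every $2$-group supporting only the trivial saturated fusion system, such as an abelian $2$-group whose invariants are distinct. We make no claim for odd primes.

The proof of Theorem~\ref{nilpotent} uses the classification of finite simple groups, through~\cite{cekl,ekks,mns} and the recent preprint~\cite{jzz}. The new ingredient is Proposition~\ref{geometric}, which describes the action of a Klein four group on the middle cohomology of certain varieties. It combines the localisation theorem in equivariant cohomology with Borel's formula for the dimensions of fixed point sets. The use of fixed points on Deligne--Lusztig varieties in block theory goes back to~\cite{rickard,bdr}, and the treatment of field automorphisms by restriction of scalars to~\cite{digne,ruhstorfer}. Blocks with one simple module were reduced to quasisimple groups, for other purposes, in~\cite{mns,jzz,zz}.

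Section~\ref{background} collects facts on Dade groups and Klein four groups. Section~\ref{varieties} contains the geometric argument, which is applied to quasisimple groups in Section~\ref{quasisimple}. We prove Theorem~\ref{nilpotent} in Section~\ref{nilsection} and Theorem~\ref{main} in Section~\ref{proofs}. Finally, in Section~\ref{small} we count the classes for the Suzuki $2$-groups of order $64$.

\section{Endopermutation modules and Klein four groups}\label{background}

Our general reference for blocks is~\cite{lin}. We write $A(Q)$ for the Brauer quotient of a $P$-algebra $A$ at $Q\le P$. Suppose that $v\in D(P)$ is the class of $V$ and that $Q\lhd R\le P$. Then $\Defres^P_{R/Q}(v)$ is the class of the Dade $R/Q$-algebra $\End_k(V)(Q)$.

\begin{proposition}\label{dade}
Let $P$ be a finite $2$-group and $v\in D(P)$.
\begin{enumerate}[(a)]
\item $D_t(P)$ is a finite $2$-group. If $\Defres^P_{R/Q}(v)=0$ whenever $R/Q\cong C_2\times C_2$, then $v\in D_t(P)$.
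\item Suppose that $P$ is not cyclic, quaternion or semidihedral. If $v\in D_t(P)$ and $\Defres^P_{N_P(Q)/Q}(v)=0$ for all $Q\ne1$, then $v=0$.
\item If $v\in D_t(P)$, then there are a group $J$ of odd order on which $P$ acts and a $k(J\rtimes P)$-module $U$ such that $\Res_JU$ is simple and $\Res_PU$ is an endopermutation module of class $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from finite generation~\cite{puig90} and the detection theorem~\cite[Theorem 13.1]{ct}. In (b) the class is endotrivial by~\cite{puig90}, and the group of endotrivial modules is torsion-free by~\cite{ct}. Part (c) is the main theorem of~\cite{mazza}, together with the description of $D_t(P)$ in~\cite[Section 8]{bouc}.
\end{proof}

Let $A$ be a primitive interior $P$-algebra with $A(P)\ne0$, and let $V$ be the indecomposable module with vertex $P$ in the class $v$. Then $(\End_k(V)\otimes A)(P)\cong A(P)$ is local, so $P$ has a unique local point on $\End_k(V)\otimes A$. For $j$ in this point, put $v*A=j(\End_k(V)\otimes A)j$. This defines an action of $D(P)$ on the isomorphism classes of such algebras. If $A$ and $v*A$ are both source algebras of blocks, then the blocks are basic Morita equivalent, they have the same fusion system, and $v$ is fixed by their inertial quotient (see~\cite[Section 7]{puig99} and~\cite[Section 9.11]{lin}).

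Suppose that a $2$-group $Q$ acts on a finite group $N$ and fixes the isomorphism class of a simple $kN$-module $S$. Since $H^1(Q,k^\times)$ and $H^2(Q,k^\times)$ vanish, $S$ extends uniquely to $N\rtimes Q$. We always regard $S$ as a $kQ$-module in this way. By uniqueness, any action of $Q$ on $S$ compatible with its action on $N$ is this one.

Let $T$ be a Klein four group. The indecomposable $kT$-modules of odd dimension are the $\Omega^nk$ for $n\in\ZZ$, and those of even dimension are projective or periodic~\cite[Section 4.3]{benson}. We call a $kT$-module \emph{level} if it has no direct summand $\Omega^nk$ with $n\ne0$. A module for a finite group is \emph{level} if its restriction to every Klein four subgroup is level.

\begin{lemma}\label{closure}
Permutation modules are level. Direct sums, direct summands, tensor products, inflations and induced modules of level modules are level. A $kT$-module which is induced or tensor induced from a proper subgroup is level.
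\end{lemma}

\begin{proof}
Every module for a proper subgroup of $T$ is a permutation module, and permutation $kT$-modules are level. This proves the first and last statements, and deals with inflation and, by the Mackey formula, with induction. The tensor product of a projective or periodic module with any module has complexity at most one, whereas $\Omega^nk$ has complexity two. This deals with tensor products.
\end{proof}

We call a block of a group $X$ \emph{transitive} if all its simple modules are conjugate under $\Aut(X)$.

\begin{lemma}\label{smalldefect}
\begin{enumerate}[(a)]
\item A simple module in a transitive block with defect groups of order at most $4$ has cyclic vertex or trivial source. In particular it is level.
\item Let $N\lhd X$ with $X/N$ elementary abelian of order at most $4$, and let $S$ be an $X$-stable simple projective $kN$-module. Then the extension of $S$ to $X$ is level. Moreover $N$ has a complement $Q$ in $X$ such that the $kQ$-module $S$ has a trivial direct summand.
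\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that the defect group is a Klein four group $T$. By~\cite[Theorem 1.1]{cekl} the source algebra is $kT$, $kA_4$ or the principal block of $kA_5$. In the first two cases all simple modules have trivial source. In the third exactly one of the three has, so the block is not transitive.

(b) The extension of $S$ is the only simple module in its block, and a defect group $Q$ of this block is a complement to $N$. Since $(\dim S)_2=|X:Q|_2$, the extension has vertex $Q$. Its source is trivial, by (a) if $|Q|=4$ and automatically otherwise.
\end{proof}

\section{Klein four groups acting on varieties}\label{varieties}

In this section varieties are smooth and quasi-affine, over an algebraically closed field of odd characteristic. We write $H^*(Y)$ and $H^*_c(Y)$ for \'etale cohomology with coefficients in $k$, obtained by extending scalars from $\FF_2$.

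Let a finite group $\Gamma$ act on $Y$, and let $e\in k\Gamma$ be an idempotent. We say that $(Y,e)$ is \emph{clean} if the natural map $eH^*_c(Y)\to eH^*(Y)$ is bijective. Let $e\mapsto e^\circ$ be the anti-automorphism of $k\Gamma$ inverting the group elements. By Poincar\'e duality, $(Y,e)$ is clean if and only if $(Y,e^\circ)$ is.

For a $2$-subgroup $Q\le\Gamma$, the fixed point variety $Y^Q$ is again smooth and quasi-affine, and its tangent space at $y$ is the space of $Q$-fixed tangent vectors to $Y$ at $y$. We also use the following standard fact. If $Q$ acts freely on an open subvariety $j:Y_0\to Y$, then $R\Gamma_c(Y_0)$ and $R\Gamma(Y,j_!k)$ are perfect complexes of $kQ$-modules (see~\cite[Proposition 3.5]{dl} and~\cite[XVII, 5.2]{sga4}).

\begin{lemma}\label{clean}
Let $(Y,e)$ be clean.
\begin{enumerate}[(a)]
\item If $Y$ has pure dimension $d$, then $eH^i_c(Y)=0$ for $i\ne d$.
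\item If $Q\le\Gamma$ is elementary abelian of order $2$ or $4$ and centralises $e$, then $(Y^Q,\Br_Q(e))$ is clean for the action of $C_\Gamma(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This argument is taken from~\cite{br}. Let $j:Y\to Y'$ be a dense open immersion into an affine variety, not necessarily smooth. The map $H^i_c(Y)\to H^i(Y)$ factors through $H^i(Y',j_!k)$, which is zero for $i>d$ by Artin's vanishing theorem. By duality the map is also zero for $i<d$.

(b) The case $|Q|=4$ follows by applying the case $|Q|=2$ twice, so let $|Q|=2$. The group $Q$ acts freely outside $Y^Q$, and perfect complexes have no Tate cohomology. Hence restriction to $Y^Q$ gives isomorphisms
\begin{align*}
\hat H^*(Q,R\Gamma_c(Y))&\cong\hat H^*(Q,k)\otimes H^*_c(Y^Q),\\
\hat H^*(Q,R\Gamma(Y))&\cong\hat H^*(Q,k)\otimes H^*(Y^Q).
\end{align*}
They are compatible with the natural maps and with the action of $C_\Gamma(Q)$. The element $e-\Br_Q(e)$ lies in $\Tr_1^Q(k\Gamma)$, so it acts as zero on Tate cohomology. Since $eR\Gamma_c(Y)\to eR\Gamma(Y)$ is a quasi-isomorphism of complexes of $kQ$-modules, the result follows.
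\end{proof}

\begin{proposition}\label{geometric}
Suppose that $Y$ has pure dimension $d$ and that $(Y,e)$ is clean. Let $T\le\Gamma$ be a Klein four group centralising $e$. Then the $kT$-module $M=eH^d_c(Y)$ is level.
\end{proposition}

\begin{proof}
Let $T_1,T_2,T_3$ be the subgroups of order $2$ in $T$, and put $e_i=\Br_{T_i}(e)$ and $e_T=\Br_T(e)$. Write $R=H^*(T,k)$, a polynomial ring in two variables, and let $x_i\in H^1(T,\FF_2)$ be the homomorphism with kernel $T_i$. For a $T$-variety $W$ put $\mathbb H(W)=H^*(T,R\Gamma_c(W))$, a graded $R$-module. By Lemma~\ref{clean}(a),
\[e\mathbb H^{m+d}(Y)=H^m(T,M).\]

Consider the restriction map
\[\rho:\mathbb H(Y)\longrightarrow\mathbb H(Y^T)=R\otimes H^*_c(Y^T).\]
The complement of $Y^T$ is the union of a subvariety on which $T$ acts freely and the subvarieties $Y^{T_i}\setminus Y^T$, on which $T/T_i$ acts freely. Hence $\ker\rho$ is annihilated by a power of $x_1x_2x_3$.

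The element $e-e_T$ is a sum of relative traces from proper subgroups of $T$. A relative trace from a subgroup of $T_i$ maps $\mathbb H(Y)$ into the annihilator of $x_i$. The target of $\rho$ is free over $R$, so $\rho e=e_T\rho$. Factorise $\rho=\rho_i'\rho_i$ through $\mathbb H(Y^{T_i})$. The same argument gives $\rho_i'e_i=e_T\rho_i'$, and therefore
\begin{equation}\label{factor}
\rho(\xi)=e_T\rho(\xi)=\rho_i'(e_i\rho_i(\xi))\qquad\text{for }\xi\in e\mathbb H(Y).
\end{equation}

For $\tau=(d_0,d_1,d_2,d_3)$, let $Y_\tau$ be the set of points of $Y^T$ at which $Y^T$ has dimension $d_0$ and each $Y^{T_i}$ has dimension $d_i$. The $Y_\tau$ are open and closed in $Y^T$ and are stable under $C_\Gamma(T)$. Suppose that $Y_\tau$ is not empty. Decomposing a tangent space under $T$ gives Borel's formula
\begin{equation}\label{borel}
d-d_0=\sum_{i=1}^3(d_i-d_0).
\end{equation}
By Lemma~\ref{clean}, $e_TH^*_c(Y_\tau)$ is concentrated in degree $d_0$. Thus the $\tau$-component of $\rho$ is a map
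\[\rho_\tau:e\mathbb H(Y)\longrightarrow R\otimes e_TH^{d_0}_c(Y_\tau).\]

We claim that the image of $\rho_\tau$ is divisible by $x_i^{d_i-d_0}$. Let $Y_i$ be the union of the components of $Y^{T_i}$ of dimension $d_i$, and choose $l\ne i$. By~\eqref{factor}, $\rho_\tau$ factors through
\[e_i\mathbb H(Y_i)=k[x_l]\otimes H^*(T/T_i,e_iR\Gamma_c(Y_i)).\]
By Lemma~\ref{clean} the second tensor factor vanishes in degrees less than $d_i$. Restriction to $Y_\tau$ is the identity on $k[x_l]$, and maps the second factor into $k[x_i]\otimes e_TH^{d_0}_c(Y_\tau)$, preserving degrees. The claim follows. Hence the image of $\rho_\tau$ is divisible by $\prod_ix_i^{d_i-d_0}$, which has degree $d-d_0$ by~\eqref{borel}.

Now suppose that $\Omega^nk$ is a direct summand of $M$. For large $m$ we have $H^m(T,\Omega^nk)=R_{m-n}$, compatibly with the action of $R$. So $e\mathbb H(Y)$ contains a copy of $R_{\ge N}$ for some $N$, with $R_{m-n}$ in degree $m+d$. This submodule is torsion-free, so some $\rho_\tau$ is nonzero on it. Take a nonzero coordinate of $\rho_\tau$ and divide by $\prod_ix_i^{d_i-d_0}$. We obtain a nonzero $R$-linear map $f:R_{\ge N}\to R$ sending $R_{m-n}$ into $R_m$. As $x_2^Nf(x_1^N)=x_1^Nf(x_2^N)$, the map $f$ is multiplication by a polynomial, necessarily of degree $n$. Therefore $n\ge0$.

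Finally, $(Y,e^\circ)$ is clean, and $e^\circ H^d_c(Y)\cong M^*$ has the summand $\Omega^{-n}k$. Hence also $-n\ge0$.
\end{proof}

\section{Blocks of quasisimple groups}\label{quasisimple}

\begin{proposition}\label{qs}
Let $X$ be a quasisimple group with centre of odd order, and let $S$ be a simple module in a transitive block $c$ of $X$. If a Klein four group $T$ acts on $X$ and fixes $S$, then the $kT$-module $S$ is level.
\end{proposition}

We may assume that $X$ acts faithfully on $S$ and that $T\le\Aut(X)$. We use the following two results.

\begin{proposition}\label{abelian}
\begin{enumerate}[(a)]
\item \textup{(\cite[Proposition 1.2]{jzz})} A transitive block of a quasisimple group has abelian defect groups.
\item \textup{(\cite[Lemma 5.2]{ekks})} Let $\bK$ be a simple simply connected algebraic group in odd characteristic, with a Frobenius endomorphism $F$. If an isolated $2$-block of $\bK^F$ has abelian defect groups, then it is unipotent of defect zero, and $\bK$ has type $G_2$, $F_4$, $E_6$ or $E_8$.
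\end{enumerate}
\end{proposition}

\begin{lemma}\label{sporadic}
Proposition~\ref{qs} holds if $X$ is not a quotient of a group $\bG^F$, where $\bG$ is simple and simply connected in odd characteristic and $F$ is a Frobenius endomorphism.
\end{lemma}

\begin{proof}
Let $D$ be a defect group of $c$. If $D=1$, apply Lemma~\ref{smalldefect}(b) to $X\rtimes T$. So assume that $D\ne1$. It is abelian by Proposition~\ref{abelian}(a). We first check that
\begin{equation}\label{four}
|D|\cdot|\Out(X)_c|_2\le4,
\end{equation}
where $\Out(X)_c$ is the stabiliser of $c$.

Groups of Lie type in characteristic $2$ are excluded by~\cite[Proposition 3.1]{mns}, which states that a transitive block in the defining characteristic has central defect. A block of $A_n$ with nontrivial abelian defect groups has weight two and three simple modules. Then $n\ne6$ and $|\Out(A_n)|=2$, so the block is not transitive. If $X={}^2G_2(q)$, then $\Out(X)$ has odd order and the Sylow $2$-subgroups are self-centralising of order $8$. The principal block is not transitive, so $|D|\le4$.

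There remain the sporadic groups, the Tits group, and the triple covers of sporadic groups and of $A_6$, $A_7$, $G_2(3)$, $\Omega_7(3)$ and $PSU_4(3)$. Their $2$-blocks are known from the character tables; see~\cite{atlas,landrock}, and compare~\cite[Propositions 2.6 and 2.11]{mns}. We need three facts.
\begin{itemize}
\item Abelian defect groups of order greater than $4$ occur only for $J_1$ and $Co_3$. These blocks have five simple modules and $\Out(X)=1$, so they are not transitive.
\item In the simple groups, every block with Klein four defect groups has three simple modules.
\item The triple covers of $A_6$ and $PSU_4(3)$ have no faithful block with nontrivial abelian defect groups.
\end{itemize}
If $X$ is simple, then $|\Out(X)|\le2$, and so $|D|=2$. For each remaining triple cover, the outer automorphism inverts the centre, and so $\Out(X)_c=1$. This proves~\eqref{four}.

Let $X_1$ be the quotient of $X\rtimes T$ by $O_2(C_{X\rtimes T}(X))$. It contains $X$ and $T$, and $|X_1:X|=|T:T\cap\Inn(X)|$. By~\eqref{four}, the block of $X_1$ covering $c$ has defect groups of order at most $4$. It is transitive: if $|D|=2$ it has one simple module, and if $|D|=4$ then $X_1=X$. Now apply Lemma~\ref{smalldefect}(a).
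\end{proof}

For the remaining groups we recall the Bonnaf\'e--Rouquier equivalence. Let $\bH$ be connected reductive with connected centre, in odd characteristic, and let $F$ be a Steinberg endomorphism. Let $s\in\bH^{*F}$ be semisimple of odd order. Let $\bL$ be an $F$-stable Levi subgroup whose dual $\bL^*$ contains $C_{\bH^*}(s)$, and let $\bP=\bL\bU$ be a parabolic subgroup with Levi complement $\bL$. Put $H=\bH^F$, $L=\bL^F$ and
\[Y=\{g\bU\in\bH/\bU: g^{-1}F(g)\in\bU F(\bU)\}.\]
This variety is smooth of pure dimension, say $d$. It is quasi-affine because $\bH/\bU$ is. The group $H$ acts on the left, and $L$ acts freely on the right. Write $e_s^H$ and $e_s^L$ for the sums of the block idempotents with semisimple label $s$.

\begin{theorem}[{\cite[Theorems 11.7 and 11.8]{br}, \cite[Theorem 7.7]{bdr}}]\label{BR}
The natural map $H^*_c(Y)e_s^L\to H^*(Y)e_s^L$ is bijective. The bimodule $H^d_c(Y)e_s^L$ induces a Morita equivalence between $kLe_s^L$ and $kHe_s^H$. A defect group of a block of $kLe_s^L$ is also a defect group of the corresponding block of $H$.
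\end{theorem}

We now complete the proof of Proposition~\ref{qs} in five steps. By Lemma~\ref{sporadic}, $X$ is a central quotient of a quasisimple group $G$, the group of fixed points of a Frobenius endomorphism of a simple simply connected group $\bG$ in odd characteristic. Automorphisms of $X$ lift uniquely to $G$. We regard $S$ as a $kG$-module and $T$ as a subgroup of $\Aut(G)$. The block of $G$ containing $S$ has the same simple modules as $c$. It is therefore transitive, and has abelian defect groups by Proposition~\ref{abelian}(a).

\begin{step}
There are $\bH$ and $F$ as above, with $[\bH,\bH]$ simply connected and $[\bH,\bH]^F=G$, and a finite group $A_0$ of algebraic automorphisms of $\bH$ commuting with $F$, such that $\Gamma=H\rtimes A_0$ maps onto $\Aut(G)$ with kernel $Z(H)$.
\end{step}

\begin{proof}
Fix a pinning of $\bG$ with maximal torus $\bT_0$. Let $\Delta$ be the group of graph automorphisms and $F_0$ the standard Frobenius map over the prime field. Both extend to $\tilde\bG=(\bG\times\bT_0)/\{(z,z^{-1}):z\in Z(\bG)\}$, which has connected centre. For $G_2$ in characteristic $3$, take instead $\tilde\bG=\bG$, and let $F_0$ be the exceptional isogeny. In all cases $G=\bG^{F_0^a\gamma}$ for some $a\ge1$ and $\gamma\in\Delta$. Put $\bH=\tilde\bG^a$ and
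\[\sigma(g_1,\dots,g_a)=(g_2,\dots,g_a,\gamma(g_1)),\qquad F=F_0\sigma,\qquad A_0=\langle\sigma,C_\Delta(\gamma)\rangle,\]
where $F_0$ and $\Delta$ act diagonally. The first projection identifies $H$ with $\tilde\bG^{F_0^a\gamma}$, and $\sigma$ acts on $H$ as $F_0^{-1}$. The assertion follows from the description of $\Aut(G)$ in~\cite[Theorem 2.5.1]{gls}.
\end{proof}

Put $Z=O_2(Z(H))$. By the Schur--Zassenhaus theorem we may lift $T$ to a subgroup of $\Gamma/Z$. Let $\Gamma_1$ be the preimage of $(H/Z)T$ in $\Gamma$.

\begin{step}\label{extend}
There is a $T$-stable simple $kH$-module $\tilde S$ which, as a $kT$-module, has $S$ as a direct summand.
\end{step}

\begin{proof}
Since $H/G$ is abelian, the simple $kH$-modules over $S$ form one orbit under $\Hom(H/G,k^\times)$. Their number is therefore odd, and $T$ fixes one of them, say $\tilde S$. As $H/GZ(H)$ is cyclic or a $2$-group, $\Res_G\tilde S$ is multiplicity-free. Its constituent $S$ and the sum of the other constituents are both $T$-invariant subspaces.
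\end{proof}

Let $\tilde b$ be the block of $\tilde S$ and $s$ its semisimple label. Take $\bL^*$ to be the smallest Levi subgroup containing $C_{\bH^*}(s)$, so that $s$ is isolated in $\bL^*$. For a choice of $\bP$, let $b_L$ and $U$ be the block and the simple module of $L$ which correspond to $\tilde b$ and $\tilde S$ under Theorem~\ref{BR}.

\begin{step}\label{central}
We have $C_{\bH^*}(s)=\bL^*$. For every choice of $\bP$, the block $b_L$ has defect group $D=O_2(Z(\bL)^F)$.
\end{step}

\begin{proof}
The group $\bK=[\bL,\bL]$ is simply connected, and $K=\bK^F\le G$ is a direct product of groups as in Proposition~\ref{abelian}(b). Let $\tilde D$ be a defect group of $b_L$, and hence of $\tilde b$. Then $\tilde D\cap G$ is a defect group of a conjugate of the block of $S$, so it is abelian. It follows that $b_L$ covers a block of $K$ with abelian defect group $\tilde D\cap K$.

The label of this block is the image of $s$ in $\bK^*$, which is isolated. By Proposition~\ref{abelian}(b) this image is trivial, $\tilde D\cap K=1$, and $Z(\bK)$ has odd order. Thus $s$ is central in $\bL^*$, and $K\times D$ has odd index in $L$. Hence $\tilde D=D$.
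\end{proof}

Let $\hat s$ be the linear character of $L/K$ determined by $s\in Z(\bL^*)$. It has odd order. Let $A$ be the stabiliser of $(\bL,\hat s)$ in $\Gamma_1$.

\begin{step}\label{parabolic}
We have $AH=\Gamma_1$ and $A\cap H=L$, and $\bP$ may be chosen to be $A$-stable.
\end{step}

\begin{proof}
The group $\Gamma_1$ fixes $\tilde b$, and so fixes the geometric conjugacy class of pairs $(\bT,\theta)$ labelled by $s$ (see~\cite[Section 5]{dl}). Regard $\theta$ as a character of the cocharacter group $X_*(\bT)$, through the usual surjection $X_*(\bT)\to\bT^F$. Since $C_{\bH^*}(s)=\bL^*$, each pair in the class is $H$-conjugate to one with $\bT\le\bL$ and $\theta=\hat s|_{\bT^F}$. For such a pair, the roots of $\bL$ are exactly the roots $\alpha$ with $\theta(\alpha^\vee)=1$, and $L=\bT^FK$. So the geometric class determines the $H$-class of $(\bL,\hat s)$, and $AH=\Gamma_1$. The equality $C_{\bH^*}(s)=\bL^*$ also gives $N_H(\bL,\hat s)=L$.

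The $2$-group $A/L$ acts on the torus $\bC=\bL/\bK$. The character $\hat s$ gives an $A$-invariant character $\theta_0$ of $X_*(\bC)$ of odd order. Let $\beta\in X_*(\bC)$ be the image of $\alpha^\vee$, where $\alpha$ is a root of $\bH$ but not of $\bL$. Then $\theta_0(\beta)\ne1$, so
\[\theta_0\Bigl(\sum_{x\in A/L}x\beta\Bigr)=\theta_0(\beta)^{|A/L|}\ne1.\]
In particular the sum is nonzero. Hence there is an $A$-invariant algebraic character $\mu$ of $\bC$ with $\langle\mu,\alpha^\vee\rangle\ne0$ for all such $\alpha$. The roots with $\langle\mu,\alpha^\vee\rangle\ge0$ define a parabolic subgroup with Levi complement $\bL$. It depends only on $(\bL,\mu)$, and so is $A$-stable.
\end{proof}

\begin{step}
Proposition~\ref{qs} holds.
\end{step}

\begin{proof}
Choose $\bP$ as in Step~\ref{parabolic}. The group $\Xi=\{(x,y)\in\Gamma_1\times A:xH=yH\}$ acts algebraically on $Y$ by $g\bU\mapsto xgy^{-1}\bU$, the product being taken in $\bH\rtimes A_0$. This extends the action of $H\times L$. Since $A$ fixes $e_s^L$ and $\tilde S$, it also fixes $U$ and $b_L$.

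Put $\bar Y=Y/D$, a smooth quasi-affine variety of pure dimension $d$. As $Z$ is central in $\bH$ and contained in $D$, the group $\bar\Xi=\Xi/(Z\times D)$ acts on $\bar Y$. By Step~\ref{central}, the image $\bar b$ of $b_L$ in $k[L/D]$ is a block of defect zero, with simple module $U$. We view $\bar b$ as an idempotent of $k\bar\Xi$ through the right action of $L/D$.

Since $Y\to\bar Y$ is a $D$-torsor, we have $R\Gamma_c(\bar Y)=R\Gamma(D,R\Gamma_c(Y))$, and likewise without supports. So $(\bar Y,\bar b)$ is clean by Theorem~\ref{BR}. The Morita bimodule $M=H^d_c(Y)b_L$ is projective over $kL$, and hence
\begin{equation}\label{tensor}
H^d_c(\bar Y)\bar b\cong M^D\cong M\otimes_{kL}k[L/D]\bar b\cong\tilde S\otimes U^*
\end{equation}
as modules for $H\times L$.

By Lemma~\ref{smalldefect}(b), $L/D$ has a complement $Q$ in $A/D$ such that the $kQ$-module $U$ has a trivial summand. Let $\varphi$ be the composite $T\to\Gamma_1/H\cong A/L\cong Q$. Embed $T$ in $\bar\Xi$ by $t\mapsto(t,\varphi(t))$. Then $T$ centralises $\bar b$, and $H^d_c(\bar Y)\bar b$ is a level $kT$-module by Proposition~\ref{geometric}.

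The module in~\eqref{tensor} is simple for $H\times L$. By uniqueness of compatible actions, \eqref{tensor} is therefore an isomorphism of $kT$-modules, where $T$ acts on $U^*$ through $\varphi$. As $U^*$ has a trivial summand, $\tilde S$ is level. By Step~\ref{extend}, so is $S$.
\end{proof}

\section{Nilpotent blocks}\label{nilsection}

Blocks covered by nilpotent blocks need not be nilpotent, so we carry out the induction in a larger class.

\begin{theorem}\label{onesimple}
If a $2$-block $B$ of a finite group $G$ has a unique simple module $S$, then $S$ is level.
\end{theorem}

\begin{proof}
Put $Z=O_{2'}(Z(G))$. We use induction on $|G:Z|$, the case $G=Z$ being trivial. Let $N/Z$ be a minimal normal subgroup of $G/Z$, let $S_0$ be a simple summand of $\Res_NS$, and let $I$ be its inertia group. By Clifford theory there is a central extension $\hat I$ of $I$ by a cyclic group of odd order, in which $N$ embeds as a normal subgroup, such that $S_0$ extends to a $k\hat I$-module $\hat S_0$ and
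\[S\cong\Ind_I^G(\hat S_0\otimes W)\]
for a simple $k[\hat I/N]$-module $W$.

On modules in the block of $W$, the functor $\Ind_I^G(\hat S_0\otimes-)$ is exact and fully faithful, and it preserves simplicity. It therefore preserves nonsplit extensions and carries this block into $B$. Hence $W$ is the only simple module in its block. Since $|I:N|<|G:Z|$, the module $W$ is level by induction. By Lemma~\ref{closure}, it remains to show that $S_0$ is level for every Klein four group $T$ which acts on $N$ and fixes $S_0$.

If $N/Z$ is a $2$-group, then $\dim S_0=1$. If $N$ has odd order, then Lemma~\ref{smalldefect}(b) applies to $N\rtimes T$. Otherwise $N$ is a central product $ZX_1\cdots X_t$ of $Z$ and quasisimple groups with centres of odd order, and $S_0=S_1\otimes\dots\otimes S_t$ with $S_i$ a simple $kX_i$-module.

We claim that the block of each $S_i$ is transitive. Replace $S_i$ by a simple module $S_i'$ in the same block. This gives a simple $kN$-module in the block of $S_0$. It lies under a simple module of $B$, that is, under $S$, and so is $G$-conjugate to $S_0$. The multiset of isomorphism classes of the pairs $(X_j,S_j)$ is thus unchanged by the replacement. Hence $(X_i,S_i')\cong(X_i,S_i)$, as claimed.

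The $kT$-module $S_0$ is a tensor product with one factor for each $T$-orbit on $\{X_1,\dots,X_t\}$. An orbit of length one gives a level factor by Proposition~\ref{qs}. Any other orbit gives a factor which is tensor induced from a proper subgroup. So $S_0$ is level by Lemma~\ref{closure}.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{nilpotent}.}
Let $B$ be a nilpotent block of $G$ with defect group $P$ and source idempotent $i$. By~\cite{puig88} we have $ikGi\cong\End_k(V)\otimes kP=v*kP$, where $v$ is the class of a source $V$ of the simple module. Let $Q\lhd R\le P$ with $R/Q$ a Klein four group, and put $i_Q=\Br_Q(i)$. Taking Brauer quotients gives an isomorphism of $R/Q$-algebras
\[i_QkC_G(Q)i_Q\cong\End_k(V)(Q)\otimes kC_P(Q).\]
The idempotent $i_Q$ lies in a single block $e_Q$ of $C_G(Q)$. This block is $R$-stable, and is nilpotent by~\cite{bp}. Let $S_Q$ be its simple module. Factoring out radicals, we obtain $\End_k(i_QS_Q)\cong\End_k(V)(Q)$ as $R/Q$-algebras.

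The extension of $S_Q$ to $C_G(Q)\rtimes(R/Q)$ is the only simple module in its block, so it is level by Theorem~\ref{onesimple}. Hence its $k[R/Q]$-summand $i_QS_Q$ is level. This summand is an endopermutation module of class $\Defres^P_{R/Q}(v)$. Its indecomposable summands with vertex $R/Q$ have odd dimension, and so are trivial. Thus $\Defres^P_{R/Q}(v)=0$, and $v\in D_t(P)$ by Proposition~\ref{dade}(a).

Conversely, let $v\in D_t(P)$ and take $J$ and $U$ as in Proposition~\ref{dade}(c). The block $\End_k(U)\otimes kP$ of $J\rtimes P$ is nilpotent, with source algebra $v*kP$.\hfill$\Box$

\section{Reductions and proof of Theorem~\ref{main}}\label{proofs}

Following~\cite{ae,eaton}, a block $C$ of a finite group $H$ is \emph{reduced} if the following hold for every $N\lhd H$:
\begin{enumerate}
\item[(R1)] each block of $N$ covered by $C$ is $H$-stable;
\item[(R2)] if $C$ covers a nilpotent block of $N$, then $N\le O_2(H)Z(H)$ and $O_{2'}(N)$ is a cyclic subgroup of $[H,H]$.
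\end{enumerate}
We repeat the reduction of~\cite[Proposition 6.1]{ae}, keeping track of sources.

\begin{proposition}\label{reduction}
Let $B$ be a $2$-block with an arbitrary defect group $P$. Then a source algebra of $B$ has the form $v*A$, where $v\in D_t(P)$ and $A$ is a source algebra of a reduced block.
\end{proposition}

\begin{proof}
Consider the pairs $(H,C)$ such that a source algebra of $B$ is $v*A$ for some $v\in D_t(P)$ and some source algebra $A$ of $C$. Write $Z=O_{2'}(Z(H))$, and choose a pair with $(|H:Z|,|H|)$ lexicographically minimal. Fong--Reynolds correspondents have isomorphic source algebras, so (R1) holds.

Suppose that $C$ covers a nilpotent block $c$ of $N\lhd H$, with defect group $Q$. In proving that $N\le O_2(H)Z$ we may replace $N$ by $NZ$, and so assume that $Z\le N$. The K\"ulshammer--Puig theorem~\cite[Theorems 1.8 and 1.12]{kp} provides:
\begin{itemize}
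\item a $2$-subgroup $P_1\le H$ with $P_1\cap N=Q$, such that $P_1N/N$ is a Sylow $2$-subgroup of $H/N$;
\item a group $M$ with Sylow $2$-subgroup $P_1$, such that $Q\lhd M$ and $M/Q\cong H/N$, and a class $\alpha\in H^2(M,k^\times)$;
\item an isomorphism of interior $P_1$-algebras $ikHi\cong\End_k(V_1)\otimes k_\alpha M$.
\end{itemize}
Here $i$ belongs to a local point of $P_1$ on $kNc$, and $V_1$ is a source of the simple module of the nilpotent block $c$ of $NP_1$. Every local pointed group on $kHc$ has a conjugate on $ikHi$. Hence, taking $P\le P_1$, the algebra $C$ has source algebra $[\Res_PV_1]*A'$, where $A'$ is a source algebra of a block of $k_\alpha M$. That is a block of a central extension of $M$ by a group of odd order.

By Theorem~\ref{nilpotent} the class $[\Res_PV_1]$ is torsion. Minimality now gives $|H:Z|\le|M|=|Q||H:N|$. Therefore $N=Q\times Z\le O_2(H)Z$.

Finally, let $\zeta$ be the character of $Z$ under $C$. Then $C$ is a block of $k_\beta(H/Z)$, where the order $n$ of $\beta$ equals the order of the restriction of $\zeta$ to $Z\cap[H,H]$. So $C$ is also a block, with the same source algebra, of a central extension of $H/Z$ by $C_n$. By minimality $|Z|\le n$. Hence $Z$ is a cyclic subgroup of $[H,H]$, and (R2) holds.
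\end{proof}

In particular, for $p=2$ it suffices to prove Puig's conjecture for reduced blocks.

From now on $P$ is a Suzuki $2$-group. Let $C$ be a standard block of $H$ with defect group $P$. Then $P$ is a Sylow $2$-subgroup of $H$, and $C_H(P)=Z(P)O_{2'}(Z(H))$. So the inertial quotient of $C$ is the image of $N_H(P)$ in $\Out(P)$. Moreover
\begin{equation}\label{TI}
P\cap{}^hP=1\qquad\text{for all }h\in H\setminus N_H(P).
\end{equation}
This is vacuous in case (i), and is the trivial intersection property of the Suzuki and unitary groups in the other cases~\cite{suzuki}.

\begin{lemma}\label{unique}
Let $A,A'\in\cS$ and $w\in D_t(P)$. If $A\cong w*A'$, then $w=0$.
\end{lemma}

\begin{proof}
Let $H$ and $H'$ be groups with standard blocks giving $A$ and $A'$. Let $1\ne Q\le P$ and $R=N_P(Q)$. By~\eqref{TI} we have $C_H(Q)\le N_H(P)$. So $C_P(Q)$ is a normal Sylow $2$-subgroup of $C_H(Q)$, and $R$ acts trivially on $C_H(Q)/C_P(Q)$. It follows that $R$ acts trivially on the semisimple quotient of $A(Q)$. Similarly $R$ acts trivially on the odd order group $J=C_{H'}(Q)/C_P(Q)$.

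Let $W$ have class $w$ and put $\Lambda=\End_k(W)\otimes kH'$. Then $A\cong j\Lambda j$ for an idempotent $j\in\Lambda^P$ with $\Br_P(j)\ne0$. Write $\End_k(W)(Q)=\End_k(W_Q)$. The semisimple quotient of $\Lambda(Q)$ is $\bar\Lambda=\End_k(W_Q)\otimes kJ$. The map $\Lambda(R)\to\bar\Lambda(R/Q)$ is induced by the homomorphism $C_{H'}(R)\to J$. The kernel of this homomorphism is a $2$-group, so the kernel of the map is nilpotent. Hence the image $\bar j$ of $j$ in $\bar\Lambda$ satisfies $\Br_{R/Q}(\bar j)\ne0$.

The algebra $\bar j\bar\Lambda\bar j$ is the semisimple quotient of $A(Q)$. It is a product of algebras $\End_k(W')$, with each $W'$ a direct summand of a sum of copies of $W_Q$. By the previous paragraph, some $W'$ has a summand with vertex $R/Q$. But $R$ acts trivially on $\End_k(W')$, and hence on $W'$. Thus $\Defres^P_{R/Q}(w)=0$. Since $P$ is not cyclic, quaternion or semidihedral, Proposition~\ref{dade}(b) gives $w=0$.
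\end{proof}

\begin{lemma}\label{exist}
If $A\in\cS$ and $v\in D_t(P)^{E_A}$, then $v*A$ is a source algebra of a block of a finite group.
\end{lemma}

\begin{proof}
Let $A$ come from the standard block $C$ of $H$, and put $n=|N_H(P):P|$. As $n$ is odd and $v$ has $2$-power order, we have $v=nu$ for some multiple $u$ of $v$. Choose $J$ and $U$ for $u$ as in Proposition~\ref{dade}(c).

Let $\tilde J$ be the direct product of $|H:P|$ copies of $J$, with the coinduced action of $H$. Then $\tilde J\rtimes H$ embeds in $(J\rtimes P)\wr\mathrm{Sym}(H/P)$, and so acts on $\tilde U=U^{\otimes|H:P|}$. The restriction of $\tilde U$ to $\tilde J$ is simple, and its restriction to $H$ is tensor induced from $\Res_PU$.

Apply the Mackey formula for tensor induction. By~\eqref{TI}, each double coset outside $N_H(P)$ contributes a module tensor induced from the trivial group. This is a permutation module with a trivial summand. So $\Res_P\tilde U$ is an endopermutation module of class
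\[\sum_{x\in N_H(P)/P}{}^xu=nu=v.\]

The summand of $k(\tilde J\rtimes H)$ lying over $\Res_{\tilde J}\tilde U$ is isomorphic to $\End_k(\tilde U)\otimes kH$ as an interior $H$-algebra. Its block $\End_k(\tilde U)\otimes C$ has nonzero Brauer quotient at the Sylow $2$-subgroup $P$. Hence it has defect group $P$, and $v*A$ is one of its source algebras.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{main}.}
Let $B$ be a block with defect group $P$. By Proposition~\ref{reduction} its source algebra is $v*A$, where $v\in D_t(P)$ and $A$ is a source algebra of a reduced block $C$ of some group $H$. Eaton~\cite[Proposition 4.5 and Theorem 1.1]{eaton} shows that a reduced block whose defect group is a Suzuki $2$-group either has a normal defect group or is one of the blocks in (ii) and (iii). In the first case $A\cong k_\alpha(P\rtimes E)$ by~\cite[Theorem 6.14.1]{lin}, and this is a source algebra of a block in (i). So $A\in\cS$, and $v$ is fixed by $E_A$ as recalled in Section~\ref{background}.

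Every pair $(A,v)$ occurs, by Lemma~\ref{exist}. If $v*A\cong v'*A'$, then $A\cong(v'-v)*A'$. So $v=v'$ by Lemma~\ref{unique}, and hence $A\cong A'$.\hfill$\Box$

\medskip

For a given $P$, only finitely many groups $H$ occur in (i)--(iii). So $\cS$ is finite, and Corollary~\ref{puig} follows.

\section{Suzuki $2$-groups of order $64$}\label{small}

A Suzuki $2$-group $P$ has exponent $4$, so the results of~\cite[Section 8]{bouc} give
\begin{equation}\label{Dt}
D_t(P)\cong(\ZZ/2)^a\oplus(\ZZ/4\oplus\ZZ/2)^b.
\end{equation}
Here $a$ is the number of pairs of complex conjugate non-real irreducible characters of $P$, and $b$ is the number of irreducible characters with Frobenius--Schur indicator $-1$. Source algebra equivalence allows any identification of defect groups, so the equivalence classes correspond to the $\Aut(P)$-orbits on the pairs in Theorem~\ref{main}. There are two Suzuki $2$-groups of order $64$~\cite[Lemma 2.1]{eaton}.

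\begin{corollary}
Up to source algebra equivalence, there are exactly $28$ blocks whose defect group is a Sylow $2$-subgroup of ${}^2B_2(8)$, and exactly $226$ blocks whose defect group is a Sylow $2$-subgroup of $PSU_3(4)$.
\end{corollary}

\begin{proof}
Let $N$ run over the maximal subgroups of $Z(P)$. Inflation gives an $\Aut(P)$-equivariant map $\bigoplus_ND_t(P/N)\to D_t(P)$. Deflation shows that it is injective, since $D_t(P/Z(P))=0$. It is bijective by~\eqref{Dt}, applied to $P$ and to the groups $P/N$. The principal blocks below have simple modules of even dimension, so they are not source algebra equivalent to blocks with normal defect group.

Let $P$ be a Sylow $2$-subgroup of ${}^2B_2(8)$. There are seven subgroups $N$, each with $D_t(P/N)\cong\ZZ/2$, and $\Aut(P)$ permutes them as $C_7\rtimes C_3$. So $D_t(P)$ is the set of subsets of seven points. The standard blocks are $k(P\rtimes E)$ for $E=1$, $C_3$, $C_7$, $C_7\rtimes C_3$, and the principal blocks of ${}^2B_2(8)$ and its automorphism group. The first gives $(128+6\cdot2+14\cdot8)/21=12$ classes, the second gives $8$, and the other four give $2$ each.

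Let $P$ be a Sylow $2$-subgroup of $PSU_3(4)$. There are three subgroups $N$, with $P/N\cong Q_8\circ D_8$ and $D_t(P/N)\cong D_t(Q_8)\cong\ZZ/4\oplus\ZZ/2$. The group $\Out(P/N)\cong S_5$ acts on this through the sign. An odd element fixes exactly four classes, because an outer involution of $Q_8$ fixes each $\Omega^nk$ and interchanges the two endotrivial modules of dimension $3$. Modulo central automorphisms, $\Aut(P)$ is $C_{15}\rtimes C_4$, and it follows that $\Aut(P)$ acts on $D_t(P)$ through $S_3$.

The standard blocks are $k(P\rtimes E)$ for $E=1$, $C_5$, $C_3$, $C_{15}$, and the principal block of $PSU_3(4)$. (The cases $C_5$ and $C_{15}$ should be added to the list in~\cite[Corollary 4.6(b)]{eaton}.) The first two give $(512+2\cdot8+3\cdot32)/6=104$ classes each, and the other three give $(8+4)/2=6$ each.
\end{proof}

\end{document}
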